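# Polynomial-Time Learning Theory for Mixtures Observed through Bags

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study mixtures sampled in two stages: one of $k$ unknown distributions on $n$ symbols is selected, and a bag of $N$ symbols is drawn from it. This is the pure topic model. Known algorithms need structural conditions on the components, long bags, or superpolynomial time. We prove that the law of a bag can be learned to total variation error $\varepsilon$ in time $\mathrm{poly}(k,n,N,1/\varepsilon)$, for every bag size and with no condition on the components or their weights. This follows from a more general theorem: arbitrary mixtures of $k$ product distributions are learnable in time polynomial in all parameters, including $k$, once each selected component is sampled *twice*. With one sample per component, statistical-query algorithms cannot achieve this. We also show that bags of size $\Theta(\varepsilon^{-2}\log k)$ are necessary and sufficient for recovering the components to transportation error $\varepsilon$ with polynomial resources. The algorithm applies ridge regression to mean embeddings. It learns a kernel under which the embedding of each component approximates its density.

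## 1. Introduction

We consider unsupervised learning from *bags*, that is, groups of observations known to share a hidden source. The words of a document on one topic form such a bag (Papadimitriou et al., 2000). So do the two copies of the genome of an individual from one population (Pritchard et al., 2000).

**Informal description of the task:** There are unknown distributions $p_1,\dots,p_k$ on an alphabet of size $n$, with unknown weights $w_1,\dots,w_k$. Nature draws $Z\sim w$ and reveals $N$ independent symbols from $p_Z$, but not $Z$. From many such bags we wish to learn the model. Think of $k$ topics, a vocabulary of $n$ words and documents of length $N$, all three large. Our questions are the following.

> Can every such mixture be learned in time polynomial in $k$, $n$ and $N$ simultaneously? How large must the bags be for the components to be recovered in polynomial time?

They correspond to two targets:

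1. **The law of a bag**, $\sum_i w_ip_i^{\otimes N}$, in total variation.
2. **The meta distribution**, $\sum_iw_i\delta_{p_i}$, in transportation distance.

Polynomial-time algorithms are known when the $p_i$ are robustly linearly independent (Kleinberg and Sandler, 2008; Anandkumar et al., 2012). Rabani et al. (2014) began the algorithmic study of arbitrary components. Their algorithm and its successors (Li et al., 2015; Gordon et al., 2020; Fan and Li, 2023) work with bags of size $2k-1$, at a cost exponential in $k$. Treating the bag as a general mixture of product distributions also costs time exponential in $k$ (Feldman et al., 2008). To our knowledge, both questions above have remained open.

We adopt the two-stage sampling viewpoint of Szabó et al. (2016). They represent a distribution seen only through a bag by its mean embedding, apply ridge regression, and control the sampling error through the closed form of the ridge solution. Their kernel is fixed and their bags carry labels. We have no labels, and we use similar operations to construct the kernel.

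Our **contributions** are as follows.

1. **Law of a bag.**
   - (a) Any mixture of $k$ product distributions on $[n]^m$ can be learned in time $\mathrm{poly}(k,m,n,1/\varepsilon)$ from *pairs* of strings that share a component (Theorem 2).
   - (b) Consequently, any topic mixture can be learned in time $\mathrm{poly}(k,n,N,1/\varepsilon)$ (Theorem 3).
2. **Meta distribution.**
   - (a) Transportation error $\sqrt{\log k/(2N)}+\varepsilon$ is attained in polynomial time (Theorem 9).
   - (b) If $N=o(\varepsilon^{-2}\log k)$, every estimator needs $k^{\omega(1)}$ bags to reach error $\varepsilon$ (Theorem 10).

The main difficulty is the growth of errors along the string. Li and Liu (2022) and Diakonikolas and Kane (2025) compress tensor powers one factor at a time, with errors that add up in Euclidean norm. We borrow that device. However, converting Euclidean error on $[n]^m$ into total variation can cost a factor $n^{m/2}$. The conversion is cheap if the norm is weighted by a product distribution within polynomial $\chi^2$-divergence of the component. We find such distributions by a martingale argument, and recompute them each time a coordinate is added. Their quality does not depend on the earlier rounds, so errors do not accumulate.

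Section 2 defines the problem and the ridge step, and Section 3 lists the assumptions. Section 4 presents the guarantees and the main steps of their proofs. Related work and conclusions follow in Sections 5 and 6. Section 7 contains the remaining proofs, and Section 8 gives examples.

## 2. The Bag Mixture Problem

We first fix notation, and then describe the sampling models and the basic step of the algorithm.

### 2.1 Notation

- **Vectors and strings.** We write $[n]=\{1,\dots,n\}$, $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\mathbf e_a$ for the standard basis vectors. For a string $x$, $x_{<s}=(x_1,\dots,x_{s-1})$. We set $\operatorname{sign}(0)=1$.
- **Measures.** A signed measure $f$ on a finite set is identified with its mass function. We put $\|f\|_1=\sum_x|f(x)|$ and $f[\sigma]=\sum_xf(x)\sigma(x)$. Total variation is $\mathrm{TV}(P,Q)=\frac12\|P-Q\|_1$. The transportation (Wasserstein-1) distance with ground metric $\mathrm{TV}$ is denoted by $\mathcal W$.
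- **Reference distributions.** For a strictly positive distribution $Q$, let $\|g\|_Q^2=\mathbb E_Qg^2$, and let $Qg$ be the measure $x\mapsto Q(x)g(x)$. Define
$$\chi(P,Q)=\sum_x\frac{P(x)^2}{Q(x)}=\|P/Q\|_Q^2\ \ge 1 .$$
This quantity is multiplicative over product distributions.

### 2.2 Learning from Bags

In the **paired model**, the components are product distributions $P_i=p_{i1}\otimes\cdots\otimes p_{im}$ on $[n]^m$. Given $Z=i$, we observe independent strings $X,X'\sim P_i$. We also allow one further independent symbol $Y\sim r_i$ in $[n]$, which may be constant. An observation has law
$$\mathsf P=\sum_{i=1}^kw_i\,P_i\otimes P_i\otimes r_i. \tag{1}$$
We write $P_i^t$ for the marginal of $P_i$ on the first $t$ coordinates.

In the **topic model**, an observation has law $\mathsf P_N=\sum_iw_ip_i^{\otimes N}$, and the meta distribution is $\mathcal M=\sum_iw_i\delta_{p_i}$. This is a paired model with $m=\lfloor N/2\rfloor$: split the bag into halves, and let $Y$ be the remaining symbol if $N$ is odd.

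**The ridge step.** Suppose we can sample pairs $(X,X')\sim\sum_iw_iP_i\otimes P_i$, for arbitrary distributions $P_i$ on a finite set $\Omega$. The step takes as input

- a strictly positive distribution $Q$ from which we can simulate,
- a set $S\subseteq\Omega$ and an accuracy $\gamma\in(0,1)$,
- a feature map $\varphi:\Omega\to\mathbb R^D$, with $D\ge k$ and $\mathbb E_Q|\varphi|^2\le D$.

It first truncates the features:
$$G=\{x\in S:|\varphi(x)|\le\sqrt D/\gamma\},\qquad\bar\varphi=\varphi1_G,\qquad\Sigma=\mathbb E_Q\bar\varphi\bar\varphi^\top .$$
Let $\hat\Sigma$ be the empirical version of $\Sigma$ on simulated points, and put $W=(\hat\Sigma+\gamma^2I)^{-1/2}$. In terms of the mean embeddings $\mu_i=\mathbb E_{P_i}\bar\varphi$,
$$T:=\mathbb E\big[W\bar\varphi(X)\,(W\bar\varphi(X'))^\top\big]=\sum_{i=1}^kw_i(W\mu_i)(W\mu_i)^\top. \tag{2}$$
Let $\hat T$ be the symmetrized empirical version of $T$ on fresh pairs. Let the columns of $U\in\mathbb R^{D\times k}$ be orthonormal eigenvectors for the $k$ largest eigenvalues of $\hat T$. The step returns $G$ and the new feature map
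$$\psi=U^\top W\bar\varphi:\Omega\to\mathbb R^k. \tag{3}$$

**Remark 1.**
- The ridge regression of the unknown density $P_i/Q$ on $\bar\varphi$ has coefficient $(\Sigma+\gamma^2I)^{-1}\mu_i$. It depends on $P_i$ only through its mean embedding.
- We never estimate an individual $\mu_i$. Their span is enough, and by (2) bags of size two reveal it.
- The matrix $T$ is positive semidefinite of rank at most $k$ for *any* feature map. Poorly represented components therefore do not disturb the others.

## 3. Assumptions

1. The observations are independent and follow one of the two models, with $m\ge1$ or $N\ge2$.
2. The number $k$, or an upper bound on it, is known.
3. Time is counted in real arithmetic operations. Sampling from an explicit finite distribution and symmetric eigendecomposition are polynomial-time primitives.

Nothing is assumed about separation, linear independence, the smallest weight or the smallest symbol probability. Throughout, $\varepsilon,\delta\in(0,1/2)$.

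## 4. Error Bounds, Running Time & Bag-size Trade-off

Section 4.1 treats the law of a bag and Section 4.2 the meta distribution. Technical derivations are deferred to Section 7.

### 4.1 Results for the Law of a Bag

**Theorem 2 (Polynomial-time learning; paired model).** *There is an algorithm that, for every law $\mathsf P$ of the form (1), uses $\mathrm{poly}(k,m,n,1/\varepsilon,\log(1/\delta))$ observations and time, and with probability at least $1-\delta$ returns a function $f\ge0$ with*
$$\|f-\mathsf P\|_1\le\varepsilon .$$
*The function $f$ can be evaluated in polynomial time. The distribution $f/\|f\|_1$ can be sampled in expected polynomial time, and is within $\varepsilon$ of $\mathsf P$ in total variation.*

Splitting each bag as in Section 2.2 gives the following at once.

**Theorem 3 (Polynomial-time learning; topic model).** *The conclusion of Theorem 2 holds for every $\mathsf P_N$, with $\mathrm{poly}(k,n,N,1/\varepsilon,\log(1/\delta))$ bags and time.*

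**Remark 4.**
- *$k$-dependence:* The degree of the polynomial is an absolute constant. It is large, and we have not optimized it.
- *The second string:* If only $X$ is observed, mixtures of $k$ product distributions encode decision trees and parities on about $\log_2k$ coordinates. Statistical-query algorithms then have complexity $m^{\Omega(\log k)}$ (Feldman et al., 2008; Chen and Moitra, 2019). Theorem 2 shows that one more draw from the same component removes this obstacle.
- *Form of the output:* The estimator is improper, meaning that $f$ need not be a mixture of $k$ products.

We now describe the proof. Set $\delta_0=\delta/(2m+1)$ and
$$\alpha=\frac{\varepsilon}{15k^3},\qquad\eta=\frac{\varepsilon}{96kmn},\qquad J=\Big\lceil\frac{48k}{\alpha}\log\frac{2k}{\delta_0}\Big\rceil. \tag{4}$$
Call a component $i$ *heavy* if $w_i\ge\alpha$. Below, "polynomial" means bounded by a fixed polynomial in the parameters of Theorem 2, uniformly in $t\le m$. The algorithm alternates between two objects.

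**Definition of a cover:** A *cover at length $t$* is a list of $J$ strictly positive product distributions on $[n]^t$, given by their marginals. For each heavy $i$, the list must contain some $Q$ with $\chi(P_i^t,Q)\le96k$.

**Definition of a decoder:** A *decoder at length $t$* consists of tests $\sigma_1,\dots,\sigma_k:[n]^t\to\{\pm1\}$ and signed measures $h_j=\bar Qu_j$, $j\in[k]$, such that:

1. $\bar Q$ is a known average of $J$ strictly positive product distributions;
2. $\sigma_j$ and $u_j$ can be evaluated in polynomial time, and $\max_x|u_j(x)|$ is polynomial;
3. $\|h_j\|_1\le2$, and the linear map $\Pi f=\sum_jf[\sigma_j]\,h_j$ satisfies $\|P_i^t-\Pi P_i^t\|_1\le\eta$ for every heavy $i$.

Thus a decoder reconstructs each heavy component linearly from a $k$-dimensional mean embedding. Note that $\|\Pi f\|_1\le2k\|f\|_1$ for every $f$.

**Proof of Theorem 2** (the four auxiliary statements are proved in Section 7.1).

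1. **Guarantee for one ridge step.**

   **Lemma 5.** *With $\mathrm{poly}(D,1/\alpha,1/\gamma,\log(1/\delta'))$ pairs and simulated points, the following holds with probability at least $1-\delta'$. Write $\theta_i=\mathbb E_{P_i}\psi$.*

   *(a) $Q(S\setminus G)\le\gamma^2$, $\psi=0$ outside $G$, $|\psi|\le\sqrt D/\gamma^2$, $\mathbb E_Q\psi\psi^\top\preceq I$, and $|\theta_i|^2\le\chi(P_i,Q)$.*

   *(b) For every heavy $i$, every $g:\Omega\to\mathbb R$ and every $\beta\in\mathbb R^D$,*
   $$\|(g-\langle\theta_i,\psi\rangle)1_G\|_Q\le\|(g-\langle\beta,\varphi\rangle)1_S\|_Q+\gamma\big(|\beta|+\|g\|_Q+1\big)+\frac{\sqrt D}{\gamma^2}\|P_i-Qg\|_1 .$$

2. **Iteration under a product reference.** When $Q$ is a product, the relative errors of successive ridge steps add up.

   **Lemma 6.** *Let $Q$ be a strictly positive product distribution on $[n]^t$. In time $\mathrm{poly}(k,n,t,1/\alpha,1/\gamma,\log(1/\delta'))$ one can find $\psi:[n]^t\to\mathbb R^k$ such that, with probability at least $1-\delta'$, $\mathbb E_Q\psi\psi^\top\preceq I$ and every heavy $i$ satisfies*
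   $$\|P_i^t-Q\langle\theta_i,\psi\rangle\|_1\le4t\gamma\sqrt{\chi(P_i^t,Q)},\qquad|\theta_i|^2\le\chi(P_i^t,Q),$$
   *where $\theta_i=\mathbb E_{P_i^t}\psi$.*

   Here $\langle\theta_i,\psi(\cdot)\rangle$ is the mean embedding of $P_i^t$ for the kernel $\langle\psi(x),\psi(x')\rangle$. The lemma says that it approximates the density $P_i^t/Q$.

3. **From a cover to a decoder.** We apply Lemma 6 to every member of a cover and merge the results by one more ridge step.

   **Proposition 7.** *From a cover at length $t-1$ one can compute, in polynomial time and with probability at least $1-\delta_0$, a decoder at length $t$.*

4. **From a decoder to a cover.** A decoder yields a next-symbol predictor. Its predictions along one observed string are the marginals of a product distribution.

   **Proposition 8.** *From a decoder at length $t$ one can compute, in polynomial time and with probability at least $1-\delta_0$, a cover at length $t$.*

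5. **Induction.** A cover at length $0$ is trivial. Alternating Propositions 7 and 8 on fresh data gives a decoder at length $m$. Only the cover, a table of at most $Jmn$ numbers, passes from one round to the next. Hence the total cost is polynomial.

6. **The final estimate.** Estimate each $b_{jj'a}=\mathbb E[\sigma_j(X)\sigma_{j'}(X')1\{Y=a\}]$ within $\varepsilon/(12k^2n)$, with total failure probability $\delta_0$. Put
   $$F=\sum_{j,j',a}\hat b_{jj'a}\;h_j\otimes h_{j'}\otimes\delta_a,\qquad f=\max(F,0).$$
   With exact coefficients, $F$ would equal $\sum_iw_i\,\Pi P_i\otimes\Pi P_i\otimes r_i$. The distance $\|P_i\otimes P_i-\Pi P_i\otimes\Pi P_i\|_1$ is at most $3\eta$ for heavy $i$, and at most $1+4k^2\le5k^2$ for every $i$. The components that are not heavy have total weight at most $k\alpha$. Therefore
   $$\|f-\mathsf P\|_1\le\|F-\mathsf P\|_1\le3\eta+5k^3\alpha+\varepsilon/3\le\varepsilon .$$
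   The density of $f$ with respect to $\bar Q\otimes\bar Q\otimes\mathrm{Unif}[n]$ is polynomially bounded, and $\|f\|_1\ge1/2$. So rejection sampling takes expected polynomial time. Normalizing $f$ at most doubles the $\ell_1$ error.

7. **Union bound.** At most $2m+1$ events of probability $\delta_0$ were excluded. ∎

### 4.2 Results for the Meta Distribution

We turn to the components of the topic model. An oracle that knows $\mathcal M$ can estimate the source of a bag by the posterior mean $\mathsf P_N(\cdot\mid X_{<N})$, the conditional law of the last symbol given the others. Its error is
$$\mathcal E_N=\mathbb E\,\mathrm{TV}\big(p_Z,\mathsf P_N(\cdot\mid X_{<N})\big).$$
We match this oracle on every instance.

**Theorem 9 (Recovery of the components).** *With $\mathrm{poly}(k,n,N,1/\varepsilon,\log(1/\delta))$ bags and time, one can compute a finitely supported $\hat{\mathcal M}$ such that, with probability at least $1-\delta$,*
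$$\mathcal W(\hat{\mathcal M},\mathcal M)\le\mathcal E_N+\varepsilon .$$
*Moreover:*
- *$\mathcal E_N\le\sqrt{\log k/(2N)}$ for every mixture;*
- *$\mathcal E_N\le ke^{-(N-1)\Delta^2}$ if $\sum_a\sqrt{p_i(a)p_j(a)}\le1-\Delta^2$ for all $i\ne j$.*

**Theorem 10 (Shorter bags do not suffice).** *Let $\kappa=\lfloor\log_2k\rfloor\ge1$, $n\ge4\kappa$ and $\varepsilon\le1/20$, and suppose that $\rho:=6000N\varepsilon^2/\kappa\le1/2$. Suppose an estimator based on $l$ bags achieves $\mathcal W(\hat{\mathcal M},\mathcal M)\le\varepsilon$ with probability at least $2/3$ for every $\mathcal M$ with at most $k$ atoms. Then*
$$l\ge\tfrac15\rho^{-\kappa/10}.$$

**Remark 11.**
- *$N$-dependence:* Bags of size $N=\lceil2\varepsilon^{-2}\log k\rceil$ give error $\varepsilon$ in polynomial time. If $N=o(\varepsilon^{-2}\log k)$, then $l=k^{\omega(1)}$ regardless of running time. So when $4\log_2 k\le n\le\mathrm{poly}(k)$ and $20\le1/\varepsilon\le\mathrm{poly}(k)$, the critical bag size is $\Theta(\varepsilon^{-2}\log k)$, both statistically and computationally.
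- *$\Delta$-dependence:* Components at pairwise Hellinger distance $\Delta$ are recovered from bags of size $O(\Delta^{-2}\log(k/\varepsilon))$. They may be linearly dependent, and $k$ may greatly exceed $n$.
- *Exact identification:* Identifying every $\mathcal M$ exactly requires $N\ge2k-1$ (Rabani et al., 2014; Vandermeulen and Scott, 2019). At fixed accuracy, exponentially shorter bags suffice.

Both theorems are proved in Section 7.2.

## 5. Related Work

**Topic models with structure.** Papadimitriou et al. (2000) assume nearly disjoint topics, and Arora et al. (2012) assume anchor words. The methods of Kleinberg and Sandler (2008) and Anandkumar et al. (2012) depend on a condition number of the topic matrix. No such quantity enters our bounds.

**Arbitrary components.** The closest work is that of Rabani et al. (2014), Li et al. (2015), Gordon et al. (2020) and Fan and Li (2023). These papers reduce the task to sparse moment problems. They reach arbitrary accuracy at bag size $2k-1$, where an exponential cost in $k$ cannot be avoided. Li et al. also treat bags of size polynomial in $k$. Theorem 3 shows that learning the law of a bag never requires exponential cost. Theorems 9 and 10 locate the bag size at which recovering the components becomes polynomial. The lower bound is a moment-matching argument in the spirit of Rabani et al. and of Regev and Vijayaraghavan (2017).

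**Mixtures of products and sequence models.** From single strings, Feldman et al. (2008) and Chen and Moitra (2019) learn mixtures of product distributions in polynomial time for fixed $k$. Kakade et al. (2023) and Liu and Moitra (2025) learn low-rank sequence models by querying conditional distributions at chosen prefixes. The latter obtain polynomial time in general, using barycentric spanners. We also use a spanner, but our data are passive.

**Implicit moments.** The coordinate-by-coordinate compression behind Lemma 6 is due to Li and Liu (2022), and was generalized by Diakonikolas and Kane (2025). Recent polynomial-time results for Gaussian models include positive ReLU networks (Diakonikolas et al., 2026; Zheng, 2026) and location mixtures (Do and Dao, 2026). A discrete alphabet offers no Euclidean geometry shared by all components. Propositions 7 and 8, which are our main technical contribution, construct a suitable geometry for each.

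**Embeddings, views and prediction.** The resolvent argument in Lemma 5 resembles the two-stage analysis of Szabó et al. (2016). Dimension reduction through two conditionally independent views appears in Ando and Zhang (2007) and Kakade and Foster (2007). Turning a distribution that dominates a family into accurate predictions is classical for Kullback–Leibler risk (Yang and Barron, 1999), and we use it in Theorem 9. Proposition 8 is a $\chi^2$ version. It succeeds only with probability of order $1/k$, which is enough for our purpose.

## 6. Conclusion

Two draws from each hidden component make arbitrary mixtures of product distributions learnable in fully polynomial time. This gives polynomial-time density estimation for the pure topic model at every bag size, and recovery of the topics from bags of the optimal order $\varepsilon^{-2}\log k$. We have not addressed practical exponents, outputs that are themselves small mixtures, or a constant fraction of corrupted bags.

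## 7. Proofs

Section 7.1 completes the proof of Theorem 2, and Section 7.2 proves Theorems 9 and 10. Two known results are stated in Section 7.3.

### 7.1 Proofs for the Law of a Bag

#### 7.1.1 Proof of Lemma 5

We have $|\bar\varphi|\le\sqrt D/\gamma$ and $\|W\|\le1/\gamma$. By Hoeffding's inequality applied to each entry, the stated sample sizes give
$$\|\hat\Sigma-\Sigma\|\le\gamma^3,\qquad\|\hat T-T\|\le\alpha\gamma^2/2$$
with probability at least $1-\delta'$. We work on this event. Then $\Sigma\preceq\hat\Sigma+\gamma^2I$, so $W\Sigma W\preceq I$. Equivalently,
$$\|\langle v,W\bar\varphi\rangle\|_Q\le|v|\qquad(v\in\mathbb R^D). \tag{5}$$

**Part (a).** The first claim is Markov's inequality, and the next two follow from (3). The fourth follows from (5). For a unit vector $v$, Cauchy–Schwarz gives
$$\langle v,\theta_i\rangle=\mathbb E_Q\big[(P_i/Q)\langle v,\psi\rangle\big]\le\sqrt{\chi(P_i,Q)}.$$

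**Part (b).** Let $\mu=\mathbb E_Q[g\bar\varphi]$ and $\vartheta=(\Sigma+\gamma^2I)^{-1}\mu$. This vector minimizes the ridge objective
$$v\mapsto\|g1_G-\langle v,\bar\varphi\rangle\|_Q^2+\gamma^2|v|^2.$$
Comparing it with $v=\beta$ and with $v=0$, and using $G\subseteq S$, we get
$$\|g1_G-\langle\vartheta,\bar\varphi\rangle\|_Q\le\|(g-\langle\beta,\varphi\rangle)1_S\|_Q+\gamma|\beta|,\qquad|\vartheta|\le\|g\|_Q/\gamma. \tag{6}$$

We have $\vartheta-W^2\mu=W^2(\hat\Sigma-\Sigma)\vartheta$ and $\theta_i=U^\top W\mu_i$. Hence
$$\langle\vartheta,\bar\varphi\rangle-\langle\theta_i,\psi\rangle=\langle v_1+v_2+v_3,\,W\bar\varphi\rangle,$$
where
$$v_1=W(\hat\Sigma-\Sigma)\vartheta,\qquad v_2=W(\mu-\mu_i),\qquad v_3=(I-UU^\top)W\mu_i .$$
We bound these three vectors.

- By (6), $|v_1|\le\gamma^{-1}\cdot\gamma^3\cdot\|g\|_Q/\gamma=\gamma\|g\|_Q$.
- Since $\mu-\mu_i=\sum_x(Qg-P_i)(x)\bar\varphi(x)$, we have $|v_2|\le\sqrt D\gamma^{-2}\|P_i-Qg\|_1$.
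- By (2), $T$ has rank at most $k$. By Weyl's inequality, every eigenvalue of $\hat T$ after the $k$-th is at most $\alpha\gamma^2/2$. So every unit vector $v$ orthogonal to the columns of $U$ satisfies $w_i\langle v,W\mu_i\rangle^2\le v^\top Tv\le\alpha\gamma^2$. For heavy $i$ this gives $|v_3|\le\gamma$.

Combining these bounds with (5) and (6) proves (b). ∎

#### 7.1.2 Proof of Lemma 6

Write $Q=q_1\otimes\cdots\otimes q_t$. On the empty string let $\psi_0=\mathbf e_1\in\mathbb R^k$, and let $G_0$ be the whole one-point space. For $s=1,\dots,t$, run the ridge step on $[n]^s$ with reference $q_1\otimes\cdots\otimes q_s$, failure probability $\delta'/t$, and
$$S=G_{s-1}\times[n],\qquad\varphi(x)=\psi_{s-1}(x_{<s})\otimes\frac{\mathbf e_{x_s}}{\sqrt{q_s(x_s)}}\in\mathbb R^{kn}.$$
The pairs are the first $s$ coordinates of $X$ and $X'$. The input is admissible because $\mathbb E_Q|\varphi|^2=n\,\mathbb E_Q|\psi_{s-1}|^2\le kn$. Call the output $(G_s,\psi_s)$. Evaluating $\psi_s$, or testing membership in $G_s$, takes $s$ matrix–vector products and norm comparisons.

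Fix a heavy $i$, and define
$$\ell_s=\frac{p_{is}}{q_s},\qquad L_s(x)=\prod_{r\le s}\ell_r(x_r),\qquad\theta^{(s)}=\mathbb E_{P_i^s}\psi_s,\qquad E_s=\|(L_s-\langle\theta^{(s)},\psi_s\rangle)1_{G_s}\|_Q .$$
Then $E_0=0$. At step $s$, apply Lemma 5(b) with $g=L_s$ and
$$\beta=\theta^{(s-1)}\otimes\big(p_{is}(a)/\sqrt{q_s(a)}\big)_{a\in[n]}.$$
The last term of that bound vanishes. Also $\langle\beta,\varphi\rangle=\langle\theta^{(s-1)},\psi_{s-1}\rangle\,\ell_s$. Since $Q$ is a product, the first term equals $E_{s-1}\|\ell_s\|_{q_s}$. By Lemma 5(a),
$$|\beta|\le\|L_{s-1}\|_Q\|\ell_s\|_{q_s}=\|L_s\|_Q.$$
As $\|L_s\|_Q\ge1$, we obtain
$$\frac{E_s}{\|L_s\|_Q}\le\frac{E_{s-1}}{\|L_{s-1}\|_Q}+3\gamma .$$
Thus $E_t\le3t\gamma\|L_t\|_Q$.

Furthermore $Q(G_t^c)\le t\gamma^2$, so $P_i^t(G_t^c)\le\sqrt t\,\gamma\|L_t\|_Q$ by Cauchy–Schwarz. Since $\psi_t$ vanishes outside $G_t$,
$$\|P_i^t-Q\langle\theta^{(t)},\psi_t\rangle\|_1\le E_t+P_i^t(G_t^c)\le4t\gamma\|L_t\|_Q .$$
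The other claims follow from Lemma 5(a). ∎

#### 7.1.3 Proof of Proposition 7

Append a uniform coordinate to each member of the cover, obtaining $Q_1,\dots,Q_J$ on $[n]^t$. This multiplies $\chi$ by at most $n$. So each heavy $i$ has an index $c$ with $\chi(P_i^t,Q_c)\le A^2$, where $A=\sqrt{96kn}$. Set
$$\gamma=\frac{\eta}{19kJA},\qquad\gamma'=\frac{\gamma^3}{8mk}.$$
Each of the $J+2$ randomized procedures below is given failure probability $\delta_0/(J+2)$.

**Local features.** Apply Lemma 6 to each $Q_c$ with accuracy $\gamma'$, obtaining $\psi_c$. Fix a heavy $i$ and its index $c$. There is a vector $\theta$ with $|\theta|\le A$ and
$$d:=\|P_i^t-Q_c\langle\theta,\psi_c\rangle\|_1\le4m\gamma'A=\frac{\gamma^3A}{2k}. \tag{7}$$

**Merging.** Let $\bar Q=J^{-1}\sum_{c'}Q_{c'}$ and $\omega_{c'}=Q_{c'}/(J\bar Q)\in[0,1]$. Define $\varphi=(\omega_{c'}\psi_{c'})_{c'\le J}\in\mathbb R^{Jk}$. Since $\bar Q\omega_{c'}^2\le Q_{c'}/J$, we have $\mathbb E_{\bar Q}|\varphi|^2\le k$. Run the ridge step with $\bar Q$, $S=[n]^t$, $\varphi$ and $\gamma$. Let $(G,\psi)$ be its output, and put $\theta_i=\mathbb E_{P_i^t}\psi$.

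Let $\beta$ equal $J\theta$ in block $c$ and zero elsewhere, and put $g=\langle\beta,\varphi\rangle$. Then
$$\bar Qg=Q_c\langle\theta,\psi_c\rangle,\qquad|\beta|\le JA,\qquad\|g\|_{\bar Q}\le\sqrt J\,|\theta|\le JA .$$
Lemma 5(b) gives
$$\|(g-\langle\theta_i,\psi\rangle)1_G\|_{\bar Q}\le3\gamma JA+\sqrt{Jk}\,\gamma^{-2}d .$$
By Cauchy–Schwarz and $\bar Q(G^c)\le\gamma^2$, we also have $\|\bar Qg1_{G^c}\|_1\le\gamma JA$. Together with (7), these yield
$$\|P_i^t-\bar Q\langle\theta_i,\psi\rangle\|_1\le4\gamma JA+\big(1+\sqrt{Jk}\,\gamma^{-2}\big)d\le5\gamma JA. \tag{8}$$
Finally, $\bar Q\ge Q_c/J$ implies $|\theta_i|^2\le\chi(P_i^t,\bar Q)\le JA^2$.

**Choosing a basis.** For $v\ne0$ let $\sigma_v=\operatorname{sign}\langle v,\psi\rangle$. By Section 7.3.2, an empirical mean $\hat{\mathbb E}$ over polynomially many draws from $\bar Q$ satisfies
$$\sup_v\big|\hat{\mathbb E}[\sigma_v\psi]-\mathbb E_{\bar Q}[\sigma_v\psi]\big|\le\gamma. \tag{9}$$
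Consider the compact set
$$K=\big\{\hat{\mathbb E}[\sigma\psi]+\gamma y:\ \sigma:[n]^t\to[-1,1],\ y\in\mathbb R^k,\ |y|\le1\big\},$$
which spans $\mathbb R^k$. The linear function $\langle v,\cdot\rangle$ is maximized over $K$ at the computable point
$$z(v)=\hat{\mathbb E}[\sigma_v\psi]+\gamma v/|v|.$$
By Section 7.3.1, we can find a basis $z_j=z(v_j)$, $j\in[k]$, in which every point of $K$ has coefficients in $[-2,2]$. Let $\zeta_1,\dots,\zeta_k$ be the dual basis, and set
$$\sigma_j=\sigma_{v_j},\qquad u_j=\langle\zeta_j,\psi\rangle,\qquad h_j=\bar Qu_j .$$

**Verification.** By (9),
$$\|h_j\|_1=\langle\zeta_j,\mathbb E_{\bar Q}[\sigma_{\zeta_j}\psi]\rangle\le\hat{\mathbb E}|u_j|+\gamma|\zeta_j|=\langle\zeta_j,z(\zeta_j)\rangle\le2 .$$
The same line gives $|\zeta_j|\le2/\gamma$, so $|u_j|\le2\sqrt{Jk}/\gamma^3$.

Let $f=\bar Q\langle\theta_i,\psi\rangle$. Then $f=\sum_j\langle\theta_i,z_j\rangle h_j$, and (9) gives $|\langle\theta_i,z_j\rangle-f[\sigma_j]|\le2\gamma|\theta_i|$. Hence $\|f-\Pi f\|_1\le4k\gamma JA$. Using (8),
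$$\|P_i^t-\Pi P_i^t\|_1\le(1+2k)\|P_i^t-f\|_1+\|f-\Pi f\|_1\le19k\gamma JA=\eta.\qquad∎$$

#### 7.1.4 Proof of Proposition 8

**An envelope.** Let $u=1+\sum_j|u_j|$ and $\nu=\bar Qu/\mathbb E_{\bar Q}u$. We have $\mathbb E_{\bar Q}u\le1+2k\le3k$, and $\Pi P_i^t\le\sum_j|h_j|\le\bar Qu$ pointwise. So for every heavy $i$ and every event $B$,
$$P_i^t(B)\le3k\,\nu(B)+\eta. \tag{10}$$

Define the smoothed predictions
$$q_s(a\mid x_{<s})=\Big(1-\frac1{2m}\Big)\nu(a\mid x_{<s})+\frac1{2mn}. \tag{11}$$
For a fixed string $x\in[n]^t$, let
$$Q_x=\bigotimes_{s=1}^tq_s(\cdot\mid x_{<s}).$$
Because $x$ is fixed, $Q_x$ is a product distribution. We claim that for every heavy $i$,
$$\Pr_{X\sim P_i^t}\big\{\chi(P_i^t,Q_X)\le48k\big\}\ge\frac1{48k}. \tag{12}$$

**Proof of (12).** Let $X\sim P_i^t$, and define
$$R_s=\prod_{r\le s}\frac{p_{ir}(X_r)}{q_r(X_r\mid X_{<r})},\qquad C_s=\prod_{r\le s}\chi\big(p_{ir},q_r(\cdot\mid X_{<r})\big),$$
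with $R_0=C_0=1$. Then $C_s\ge1$ and $C_t=\chi(P_i^t,Q_X)$. Given $X_{<s}$, the symbol $X_s$ has law $p_{is}$. So the conditional mean of the $s$-th factor of $R_s$ is the $s$-th factor of $C_s$. Hence $R_s/C_s$ is a martingale with mean one.

Let $\tau$ be the first $s\le t$ with $R_s>12k$, and $\tau=\infty$ if there is none. The event $B=\{\tau\le t\}$ is a disjoint union of cylinders, one for each prefix $y$ at which the threshold is first crossed. Since $(1-\frac1{2m})^m\ge\frac12$, equation (11) gives $\prod_rq_r(y_r\mid y_{<r})\ge\nu(y)/2$. Each such prefix therefore has $P_i^t(y)>6k\,\nu(y)$. Summing over the prefixes and using (10),
$$P_i^t(B)\le\tfrac12P_i^t(B)+\eta,\qquad\text{so}\qquad P_i^t(B)\le2\eta .$$

Every factor of $R_s$ is at most $2mn$, so $R_\tau\le24kmn$ on $B$. Outside $B$ we have $R_t\le12k$. Optional stopping at $\min(\tau,t)$ and the choice (4) of $\eta$ now give
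$$1\le24kmn\cdot2\eta+12k\,\mathbb E[1/C_t]\le\tfrac12+12k\,\mathbb E[1/C_t].$$
Thus $\mathbb E[1/C_t]\ge1/(24k)$. On the other hand, $1/C_t\le1$ implies
$$\mathbb E[1/C_t]\le\frac1{48k}+\Pr\{C_t\le48k\}.$$
This proves (12).

**Drawing the list.** Take the first $t$ coordinates $x^{(1)},\dots,x^{(J)}$ of $J$ fresh observations. For a given heavy $i$, each of them satisfies $\chi(P_i^t,Q_{x^{(c)}})\le48k$ with probability at least $\alpha/(48k)$. By (4), with probability at least $1-\delta_0/2$, every heavy $i$ has such a string in the list.

**Computing the list.** As a function of $a$, the probability $\nu(a\mid x_{<s})$ is proportional to
$$\bar Q(x_{<s}a)\;\mathbb E_{\bar Q}\big[u\mid\text{the string begins with }x_{<s}a\big].$$
Since $\bar Q$ is a known mixture of $J$ products, we can compute the first factor and simulate the conditional law in the second. The function $u$ lies between $1$ and a polynomial. By Hoeffding's inequality, polynomially many simulations estimate all $Jtn$ conditional means within a factor $1\pm\frac1{4m}$, with probability at least $1-\delta_0/2$.

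Normalize these estimates and smooth them as in (11). This gives strictly positive distributions $\hat q_s\ge(1-\frac1{2m})q_s$. Their product satisfies $\hat Q_x\ge Q_x/2$, and so $\chi(P_i^t,\hat Q_x)\le2\chi(P_i^t,Q_x)$. The distributions $\hat Q_{x^{(c)}}$, $c\le J$, form a cover. ∎

### 7.2 Proofs for the Meta Distribution

#### 7.2.1 Proof of Theorem 9

**The estimator.** Obtain $f$ from Theorem 3 with accuracy $\varepsilon/3$ and failure probability $\delta/2$. For $x\in[n]^{N-1}$, let $\hat p_x$ be the normalization of $f(x,\cdot)$, or the uniform distribution if that vector is zero. Write $f(x)$ and $\mathsf P_N(x)$ for the marginals. Then
$$\mathsf P_N(x)\,\|\hat p_x-\mathsf P_N(\cdot\mid x)\|_1\le|\mathsf P_N(x)-f(x)|+\|f(x,\cdot)-\mathsf P_N(x,\cdot)\|_1 .$$
Summing over $x$ and applying the triangle inequality gives
$$\mathbb E\,\mathrm{TV}(p_Z,\hat p_{X_{<N}})\le\mathcal E_N+\varepsilon/3.$$

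Draw $O((k+\log(1/\delta))/\varepsilon^2)$ fresh bags, and let $\hat{\mathcal M}$ be the empirical distribution of their estimates $\hat p$. With probability at least $1-\delta/2$, both of the following hold:

- their average error is at most $\mathcal E_N+2\varepsilon/3$;
- the empirical distribution of their hidden indices is within $\varepsilon/3$ of $w$ in total variation.

Transporting each estimate to the source of its bag gives $\mathcal W(\hat{\mathcal M},\mathcal M)\le\mathcal E_N+\varepsilon$.

**General bound on $\mathcal E_N$.** By exchangeability, the conditional mutual informations
$$I(Z;X_s\mid X_{<s})=H(X_s\mid X_{<s})-H(X_1\mid Z)$$
are nonincreasing in $s$. Their sum over $s\le N$ is at most $H(Z)\le\log k$. Hence
$$\mathbb E\,\mathrm{KL}\big(p_Z\,\|\,\mathsf P_N(\cdot\mid X_{<N})\big)=I(Z;X_N\mid X_{<N})\le\frac{\log k}N .$$
Pinsker's and Jensen's inequalities give $\mathcal E_N\le\sqrt{\log k/(2N)}$.

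**Bound under separation.** Put $a_i(x)=w_ip_i^{\otimes(N-1)}(x)$. The error of the posterior mean is at most the posterior probability of the wrong indices. Therefore
$$\mathcal E_N\le\sum_{i\ne j}\sum_x\frac{a_i(x)a_j(x)}{\sum_ra_r(x)}\le\sum_{i\ne j}\sum_x\sqrt{a_i(x)a_j(x)}\le\Big(\sum_i\sqrt{w_i}\Big)^2(1-\Delta^2)^{N-1}\le ke^{-(N-1)\Delta^2}.\qquad∎$$

#### 7.2.2 Proof of Theorem 10

**Two codes.** Let $r=2\kappa$. A Hamming ball of radius $r/10$ in $\mathbb F_2^r$ has at most $2^{0.47r}$ points. So for every subspace of dimension at most $r/2$, some vector is at distance more than $r/10$ from it. Adding such vectors greedily gives a subspace $V$ of dimension $\kappa$ whose nonzero elements have weight more than $r/10$. Its dual $\mathcal C=V^\perp$ also has dimension $\kappa$. Choose $y$ at distance more than $r/10$ from $\mathcal C$.

**Two mixtures.** Put $\Delta=20\varepsilon\le1$. For $c\in\mathbb F_2^r$, define a distribution on the $4\kappa$ symbols $(a,b)\in[r]\times\{\pm1\}$ by
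$$p_c(a,b)=\frac{1+\Delta b(-1)^{c_a}}{2r}.$$
Then $\mathrm{TV}(p_c,p_{c'})$ is $\Delta/r$ times the Hamming distance between $c$ and $c'$. Let $\mathcal M$ and $\mathcal M'$ be uniform on $\{p_c:c\in\mathcal C\}$ and $\{p_c:c\in\mathcal C+y\}$, respectively. Each has $2^\kappa\le k$ atoms, and
$$\mathcal W(\mathcal M,\mathcal M')>\Delta/10=2\varepsilon.$$

**Closeness of the bag laws.** With respect to the uniform law, $p_c^{\otimes N}$ has density
$$\sum_{S\subseteq[N]}\Delta^{|S|}(-1)^{\langle c,v_S\rangle}\prod_{s\in S}b_s,\qquad v_S=\sum_{s\in S}\mathbf e_{a_s}\in\mathbb F_2^r .$$
The averages of $(-1)^{\langle c,v_S\rangle}$ over $\mathcal C$ and over $\mathcal C+y$ agree unless $v_S\in V\setminus\{0\}$. That case requires $|S|>\kappa/5$. Given $a_1,\dots,a_N$, the products $\prod_{s\in S}b_s$ are orthonormal under the uniform law. By Cauchy–Schwarz and $5eN\Delta^2/\kappa\le\rho\le1/2$,
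$$\|\mathsf P_N-\mathsf P_N'\|_1^2\le4\sum_{j>\kappa/5}\binom Nj\Delta^{2j}\le4\sum_{j>\kappa/5}\Big(\frac{eN\Delta^2}j\Big)^j\le8\rho^{\kappa/5}.$$

The assumed estimator distinguishes $\mathcal M$ from $\mathcal M'$ with probability at least $2/3$ under each. Hence
$$\tfrac13\le l\cdot\mathrm{TV}(\mathsf P_N,\mathsf P_N')\le\sqrt2\,l\rho^{\kappa/10},$$
which gives the claim. ∎

### 7.3 Supplementary Lemmas

#### 7.3.1 Barycentric spanners (Awerbuch and Kleinberg, 2008)

Let $K\subset\mathbb R^k$ be a compact set that spans $\mathbb R^k$, given by an oracle that maximizes linear functions over it. With polynomially many (in $k$) operations and oracle calls, one can select $k$ of the oracle's answers that form a basis in which every point of $K$ has coefficients in $[-2,2]$.

#### 7.3.2 Uniform convergence over halfspaces

Let $\psi$ be a random vector in $\mathbb R^k$ with $|\psi|\le B$. An empirical mean over $\mathrm{poly}(k,B/\gamma,\log(1/\delta'))$ independent copies satisfies, with probability at least $1-\delta'$,
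$$\sup_v\big|(\hat{\mathbb E}-\mathbb E)[\operatorname{sign}\langle v,\psi\rangle\,\psi]\big|\le\gamma .$$
This is the Vapnik–Chervonenkis bound applied to each coordinate. It holds because halfspaces in $\mathbb R^k$ produce at most $(l+1)^{k+1}$ sign patterns on $l$ points (see Devroye and Lugosi, 2001, Chapters 3–4).

## 8. Discussion of Our Assumptions

The main requirement is the second, identically distributed string. It is available in several familiar models.

- **Diploid genotypes.** In the no-admixture model of Pritchard et al. (2000), an individual from population $i$ has two independent alleles with law $p_{it}$ at each locus $t$. Ordering each pair at random produces $(X,X')$ exactly. Theorem 2 gives a sampler for the genotype law in time polynomial in the numbers of populations, loci and alleles.

- **Poisson counts.** Consider a mixture of products of Poisson laws with rates at most $\Lambda$. Splitting each count by fair coins gives two conditionally independent copies at half the rates. Capping the counts at $O(\Lambda+\log(m/\varepsilon))$ preserves the form (1) and changes the law by at most $\varepsilon$. So a sampler for the mixture can be learned from *single* observations in time $\mathrm{poly}(k,m,\Lambda,1/\varepsilon)$.

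- **Several topics per document.** Suppose each document mixes at most $r$ of $K$ topics, with an arbitrary law for the proportions. The possible laws $p^{\otimes N}$ span a space of dimension at most $K^r(N+1)^r$. By Carathéodory's theorem, the law of a bag is a mixture of at most $K^r(N+1)^r+1$ of them. Theorem 3 learns it in time $(KN)^{O(r)}\,\mathrm{poly}(n,1/\varepsilon)$.

- **Labelled bags.** Suppose each bag has a label from a finite set, conditionally independent of the bag given $Z$. After enlarging the alphabet, the label can be included in $Y$. The plug-in classifier built from $f$ exceeds the Bayes risk by at most $\|f-\mathsf P\|_1\le\varepsilon$, at every bag size.
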